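\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,euscript,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\scrD}{\EuScript{D}}
\newcommand{\scrL}{\EuScript{L}}
\newcommand{\scrO}{\EuScript{O}}
\newcommand{\scrR}{\EuScript{R}}
\newcommand{\scrU}{\EuScript{U}}
\newcommand{\scrX}{\EuScript{X}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\Res}{Res}
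\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Local forms for compound Du Val singularities and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper classifies compound Du Val (cDV) singularities up to isomorphism, and with them the flops of Gorenstein terminal $3$-folds, in every Dynkin type and with any number of exceptional curves. We encode a cDV singularity by an arc in a Cartan subalgebra, and then (1) describe the ambiguity in this encoding by explicit flows built from the invariants of the Weyl group, (2) reduce every arc to a polynomial normal form, and determine exactly when two normal forms give isomorphic singularities, (3) prove a closed formula for the number of moduli of an isolated cDV singularity with a volume form.

As special cases, we give explicit forms for potentials on the double of any ADE quiver, and we show that the smooth flops which are simple in the sense of Arnold consist of two infinite series and three exceptional cases.
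\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\parskip 5pt

\section{Introduction}

\subsection{Motivation}
Flops connect the minimal models of a $3$-fold, and their local classification is a basic problem of birational geometry. A flop of Gorenstein terminal $3$-folds lies over an isolated compound Du Val (cDV) singularity $\scrR$ \cite{R}, and all flopping contractions over $\scrR$ can be recovered from $\scrR$ \cite{P}. The problem is thus to classify these rings. For smooth flops, it is equivalent to classifying contraction algebras up to derived equivalence \cite{JKM}.

Zhang \cite{Z} realised the Type $A$ potentials on the double $A_n$ quiver by crepant resolutions of $cA_n$ singularities. He classified those without loops for $n\leq 3$, and left open how to extend the normalization to larger $n$. On the geometric side, Type $A$ is the Zariski moduli problem for plane curves, solved in \cite{HH,HR}. In Types $D$ and $E$ there is no such reduction to plane curves. There Brown and Wemyss \cite{BW1,BW2} classified the smooth flops of a single curve. From length three onwards their list still contains isomorphic members, and they name the recognition of a given flop and the dimension of the moduli among the remaining problems \cite[\S1]{BW2}. Singular flops are raised as a further problem in \cite[\S1]{W}.

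In this paper we treat all cDV singularities at once. The number of curves is arbitrary, the flopping $3$-fold may be singular, and the normal forms come with an exact isomorphism criterion.

\subsection{Main Results}\label{sec:main}
Let $\Delta$ be an ADE diagram with $n$ vertices, root system $\Phi$, Cartan subalgebra $\h$, Weyl group $W$ and exponents $m_1\leq\dots\leq m_n$. Choose basic invariants $u_i\in\C[\h]^W$ of degree $m_i+1$. Set $d=1,2,3,4,6$ in Types $A$, $D$, $E_6$, $E_7$, $E_8$ respectively.

An \emph{arc} is a Puiseux series $\gamma=\sum_{\rho>0}\gamma_\rho t^\rho$ with coefficients in $\h$ such that every $u_i(\gamma)$ lies in $\C[[t]]$. It has a \emph{monodromy} $w\in W$ and \emph{root valuations} $r(\alpha)=\val\alpha(\gamma)$ for $\alpha\in\Phi$. Pulling back the versal deformation of the Du Val singularity along $\gamma$ gives a ring $\scrR_\gamma$ with a volume form $\omega_\gamma$. Every cDV singularity arises in this way, but from many different arcs, since the function $t$ can be changed.

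Put $r=\val\gamma$, and call $\gamma$ \emph{admissible} if $1/d\leq r<\infty$. Let $\scrL^{>c}(\gamma)$ be the $\C[[t]]$-module generated by the series $t^k\,\nabla u_i(\gamma)$ with $k\geq0$ and $k+r(m_i-1)>c$. Set
\begin{equation}\label{eq:D}
\scrD(\gamma)=\partial_t\scrL^{>1}(\gamma)+\scrL^{>0}(\gamma),\qquad \scrD^\omega(\gamma)=\partial_t\scrL^{>1}(\gamma).
\end{equation}
Write $L_\rho(\gamma)\subseteq\h$ for the space of $t^\rho$-coefficients of those elements of $\scrD(\gamma)$ which have valuation at least $\rho$. An admissible arc is \emph{normal} if $\gamma_\rho$ is orthogonal to $L_\rho(\gamma)$ for every $\rho>r$, with respect to the standard Hermitian form on $\h$.

The following is the main result.

\begin{theorem}[\ref{thm:class}]\label{thm:A}
Every cDV singularity, isolated or not, is isomorphic to $\scrR_\gamma$ for a normal arc $\gamma$, and every normal arc is a polynomial in a root of $t$. The diagram $\Delta$, and the monodromy and root valuations up to $\Aut\Phi$, depend only on the singularity. For normal arcs $\gamma$ and $\gamma'$, the following hold.
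\begin{enumerate}
\item If $r>1/d$, then $\scrR_\gamma\cong\scrR_{\gamma'}$ if and only if
\[
\gamma'(t)=b\,\sigma\gamma(ct)\quad\text{for some } b,c\in\C^\times \text{ and }\sigma\in\Aut\Phi .
\]
\item If $r=1/d$, the same criterion holds after allowing one linear change of $t$ by the other coordinates of lowest weight, followed by renormalization.
\end{enumerate}
The pairs $(\scrR,\omega)$, where $\omega$ is a volume form, are classified in the same way, with $\scrD^\omega$ in place of $\scrD$ and with $b=c$.
\end{theorem}

For $\Delta\neq A_1$, the linear change in (2) has one parameter, or two in Type $D_4$. It is the source of the cross-ratio which appears for three curves in \cite[\S6]{Z}. The conditions for $\scrR_\gamma$ to be the base of a flop, or of a smooth flop, can be read from $\gamma$ by \ref{thm:PKM}. This gives the following.

\begin{cor}[\ref{cor:flops}]
Normal arcs classify the flops of Gorenstein terminal $3$-folds. They also classify the contraction algebras of smooth flops, with any number of curves, up to derived equivalence.
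\end{cor}

As for plane curves, the spaces $L_\rho(\gamma)$ are found by finite linear algebra, and we do not give a closed formula for them in general. In the presence of a volume form, however, the number of moduli does have a closed formula. The rational numbers $\rho_1,\dots,\rho_n$ below are defined in \ref{not:T}, and depend only on the monodromy and the root valuations.

\begin{theorem}[\ref{thm:moduli}]
If $\gamma$ is admissible and $\scrR_\gamma$ is isolated, then the number of moduli of $(\scrR_\gamma,\omega_\gamma)$ is
\[
\sum_{\alpha>0}r(\alpha)-\sum_{i=1}^n\rho_i-n+1 .
\]
For the base of a smooth flop with Gopakumar--Vafa (GV) invariants $n_\beta$, this equals $\sum_\beta n_\beta-\sum_i\lfloor\rho_i\rfloor-n+1$.
\end{theorem}

\subsection{Special cases}
Arcs with trivial monodromy correspond to potentials on the double of $\Delta$ with a loop at each vertex. In Type $A$ this is the quiver of \cite{Z}. For these arcs we show in \ref{thm:split} that the volume-preserving normal form is obtained by bounding the degree of each coordinate of $\gamma$. The bounds come from the Smith form of the Jacobian matrix of the invariants, and we compute them for all $n$ in Types $A$ and $D$.

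We also determine the analogue for flops of Arnold's simple singularities \cite{A}. Since ``simple flop'' usually refers to a single curve, we call a smooth flop \emph{$0$-modal} if its small deformations contain only finitely many flops up to isomorphism.

\begin{theorem}[\ref{thm:simple}]\label{thm:C}
A smooth flop is $0$-modal if and only if its base is one of the following.
\begin{enumerate}
\item $yz=x^2-t^{2k}$ for some $k\geq1$.
\item $yz=t(x^2-t^{2k})$ for some $k\geq1$.
\item The base of one of the three length two flops with potential $xy^2+x^4$, $xy^2+x^4+x^3$ or $xy^2+x^4+x^5$.
\end{enumerate}
\end{theorem}

The description of flops by arcs is due to Pinkham and Katz--Morrison \cite{P,KM}, and root valuations were studied in \cite{GKM}. Proposition \ref{prop:torelli} is a formal version of known results on period maps and meromorphic volume forms \cite{L,VG,KL}. We normalize in the manner of \cite{HH,HR}, using flows as in \cite{FR} and the classical theory of triangular actions \cite{Ro}. For plane curves, the volume-preserving problem is studied in \cite{IJ}. The expressions $\partial_t\nabla u_i(\gamma)$ are familiar as flows of hydrodynamic type on $\h/W$; see \cite{D}. What is new here is that these flows account for the change of the hyperplane section in every Dynkin type, together with the classification that follows.

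\subsection*{Conventions}
We work over $\C$ with complete local rings.
\begin{enumerate}
\item A cDV singularity is assumed to be singular. We exclude the product of a Du Val singularity with a line, which corresponds to $\gamma=0$.
\item A \emph{volume form} on $\scrR$ is a generator of its dualizing module.
\item We write $\scrO=\C[[x,y,z,t]]$, with maximal ideal $\m$, and $\Omega=dx\,dy\,dz\,dt$.
\item A family of series depends \emph{polynomially} or \emph{holomorphically} on a parameter if each coefficient does.
\end{enumerate}

\section{Algebraic Preliminaries}

This section collects the facts about arcs and invariants used below. We identify $\h$ with $\h^*$ by the Killing form, and write $u=(u_1,\dots,u_n)\colon\h\to\C^n$.

By \cite{So}, the $W$-equivariant polynomial maps $\h\to\h$ form a free $\C[\h]^W$-module with basis $\nabla u_1,\dots,\nabla u_n$. The determinant of this basis is a nonzero multiple of $\prod_{\alpha>0}\alpha$, and $\nabla u_1$ is a multiple of the identity. An equivariant map $V$ preserves each root hyperplane. Hence, if $V$ is homogeneous of degree $j+1$, then
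\begin{equation}\label{eq:div}
\alpha\circ V=\alpha\cdot\beta\quad\text{with $\beta$ a homogeneous polynomial of degree $j$.}
\end{equation}

\begin{notation}
Every $a\in(t\C[[t]])^n$ equals $u(\gamma)$ for an arc $\gamma$, unique up to $W$, with exponents in $\frac1{|W|}\Z$. Note that $\val\gamma=\min_i\val a_i/(m_i+1)$.
\begin{enumerate}
\item A series $\xi=\sum\xi_\rho t^\rho$ \emph{has monodromy} $w$ if $w\xi_\rho=e^{2\pi i\rho}\xi_\rho$ for all $\rho$. Every arc has some monodromy $w\in W$.
\item Write $Z(\gamma)\subseteq\h$ for the intersection of the hyperplanes $\ker\alpha$ with $r(\alpha)=\infty$.
\item Call $\gamma$ \emph{regular} if $Z(\gamma)=\h$. In this case $w$ is unique.
\end{enumerate}
\end{notation}

The series $\nabla u_i(\gamma)$ take values in $Z(\gamma)$ and have monodromy $w$. The following is a converse in high order.

\begin{lemma}\label{lem:cramer}
There is a number $M$, depending only on the root valuations of $\gamma$, with the following property. Every $Z(\gamma)$-valued series $\xi$ with monodromy $w$ and $\val\xi\geq M$ can be written as
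\[
\xi=\sum_i c_i\nabla u_i(\gamma),\qquad c_i\in\C[[t]],\quad \val c_i\geq\val\xi-M .
\]
If $\gamma$ is regular, we may take $M=\sum_{\alpha>0}r(\alpha)$. Furthermore, the differential $du_\gamma$ is injective on $Z(\gamma)$-valued Puiseux series.
\end{lemma}
\begin{proof}
Set $Z=Z(\gamma)$, and let $\lambda\in Z$ lie on no root hyperplane other than those containing $Z$. The stabilizer $W_\lambda$ has fixed space $Z$, and $\h/W_\lambda\to\h/W$ is \'etale at $\lambda$. Hence the vectors $\nabla u_i(\lambda)$ span $Z$.

By the Nullstellensatz, a power of $\prod_{r(\alpha)<\infty}\alpha$ lies in the ideal of maximal minors of $(\nabla u_i)|_Z$. So some maximal minor has valuation at most $M$ along $\gamma$, with $M$ as claimed. Now apply Cramer's rule to the corresponding gradients. The coefficients obtained are unique, hence invariant under monodromy, and so lie in $\C[[t]]$. The last statement holds since the Killing form is nondegenerate on $Z$.
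\end{proof}

\section{Geometric Preliminaries}

In this section we attach an arc to a cDV singularity with a volume form and a chosen hyperplane section (see \ref{prop:torelli}). We then show that a general section gives an admissible arc, and recall how flops are read from arcs.

\subsection{Periods}
Fix the following equations and degrees, where $h$ is the Coxeter number.
\[
\begin{array}{llll}
\toprule
\Delta & f & \deg(x,y,z) & h=\deg f\\
\midrule
A_n & yz+x^{n+1} & (1,\frac{n+1}2,\frac{n+1}2) & n+1\\
D_n & z^2+xy^2+x^{n-1} & (2,n-2,n-1) & 2n-2\\
E_6 & z^2+y^3+x^4 & (3,4,6) & 12\\
E_7 & z^2+y^3+yx^3 & (4,6,9) & 18\\
E_8 & z^2+y^3+x^5 & (6,10,15) & 30\\
\bottomrule
\end{array}
\]
In each case the three degrees sum to $h+1$, and the smallest is $\deg x=d$. Let $\phi_1,\dots,\phi_n$ be the basis of the Jacobian ring of $f$ consisting of powers of $x$, together with $y$ in Type $D$ and monomials $x^jy$ in Type $E$. Number them so that $\deg\phi_i=h-m_i-1$, and set
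\[
\mathbf F=f+\textstyle\sum_i u_i\phi_i\in\C[x,y,z,u].
\]

The base of this family is identified with $\h/W$ as follows \cite{L,Sl}. After pulling back to $\h$ there is a simultaneous resolution, whose fibres have second homology the root lattice. The form $\Res(dx\,dy\,dz/\mathbf F)$ extends to this resolution, and its class on the fibre over $\lambda\in\h$ is $\lambda$. We choose the basic invariants $u_i$ accordingly. The modules $\scrL^{>c}(\gamma)$ do not depend on this choice.

For $g\in\C[x,y,z]$, let $\Per(g)(\lambda)\in\h$ be the class of $\Res(g\,dx\,dy\,dz/\mathbf F)$ on the fibre over $\lambda$. Thus $\Per(1)$ is the identity.

\begin{lemma}\label{lem:per}
If $g$ is homogeneous, then $\Per(g)$ is an equivariant polynomial map of degree $\deg g+1$. The maps $\Per(\phi_i)$ form a basis of the module of equivariant polynomial maps.
\end{lemma}
\begin{proof}
The map $\Per(g)$ is holomorphic, equivariant and homogeneous, which proves the first statement. The determinant of the $\Per(\phi_i)$ has degree $\sum(h-m_i)=\sum m_i$. It is nonzero, since the corresponding forms give a basis of $H^2$ of the Milnor fibre \cite{B}. So the matrix expressing the $\Per(\phi_i)$ in terms of the $\nabla u_i$ has nonzero constant determinant.
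\end{proof}

A volume form on $\scrO/F$ can be written as $\Res(\Omega/F)$ after multiplying $F$ by a unit. We therefore let an automorphism $\varphi$ of $\scrO$ act on equations by $\varphi^*(\Omega/F)=\Omega/(\varphi*F)$. A derivation $D$ then acts by
\[
D*F=D(F)-F\dv D .
\]
We use the same notation in three variables, and call $D$ \emph{vertical} if it involves only $\partial_x,\partial_y,\partial_z$.

\begin{lemma}\label{lem:split}
There are graded $\C[u]$-linear maps $\kappa\colon\C[x,y,z,u]\to\C[u]^n$, and $\delta$ from $\C[x,y,z,u]$ to vertical derivations, such that
\[
G=\delta(G)*\mathbf F+\textstyle\sum_i\kappa_i(G)\phi_i
\]
for all $G$. They satisfy $\delta(\phi_i)=0$, and $\kappa(D*\mathbf F)=0$ for vertical $D$. Moreover, for $g\in\C[x,y,z]$ and $\lambda,v\in\h$, at the point $u(\lambda)$ we have
\begin{equation}\label{eq:kappa}
\kappa(g\mathbf F)=-du_\lambda\big(\Per(g)(\lambda)\big),\qquad
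\sum_j(du_\lambda v)_j\,\kappa(g\phi_j)=du_\lambda\big(d\Per(g)_\lambda v\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $E$ be the Euler derivation of $\C[x,y,z]$. For homogeneous $k$ we have $(kE)*f=-(\deg k+1)kf$. It follows that the elements $D*f$ form exactly the Jacobian ideal of $f$. By the graded Nakayama lemma, $\C[x,y,z,u]$ is the sum of $B=\{D*\mathbf F\mid D\text{ vertical}\}$ and $\sum\C[u]\phi_i$.

Let $\lambda$ lie on no root hyperplane. Define $\Pi(G)\in\h$ by integrating $-(2\pi i)^{-1}G\,dx\,dy\,dz/\mathbf F^2$ over the Leray tubes of the vanishing cycles. For $G\in B$ this form is exact, so $\Pi(G)=0$. Differentiating under the integral gives
\[
\Pi(g\phi_j)=\partial\Per(g)/\partial u_j,\qquad\text{and clearly}\qquad \Pi(g\mathbf F)=-\Per(g).
\]
In particular the $\Pi(\phi_j)=\partial\lambda/\partial u_j$ are linearly independent. Hence the sum is direct, the $\phi_j$ are free generators of the second summand, and the projection $\kappa$ equals $du\circ\Pi$. This proves \eqref{eq:kappa} for general $\lambda$, and so for all $\lambda$.

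Finally, $B$ is a direct summand of a free module, so $D\mapsto D*\mathbf F$ has a graded section over $B$. Composing this with the projection to $B$ gives $\delta$.
\end{proof}

\subsection{The arc of a hyperplane section}

\begin{notation}\label{not:wt}
We adopt the following notation.
\begin{enumerate}
\item For $a\in(t\C[[t]])^n$, substituting $u=a$ and completing gives $F_a\in\scrO$ and maps $\kappa_a$, $\delta_a$ on $\scrO$. For an arc $\gamma$, set $F_\gamma=F_{u(\gamma)}$, $\scrR_\gamma=\scrO/F_\gamma$ and $\omega_\gamma=\Res(\Omega/F_\gamma)$.
\item Given $r>0$, let $t$ have \emph{weight} $1$, and let $x,y,z$ have weight $r$ times their degree. Write $\scrO_{>c}$ for the ideal of series all of whose terms have weight greater than $c$. An automorphism is \emph{filtered} if it preserves these ideals.
\item Let $\scrU^\omega$ be the group of filtered automorphisms which induce the identity on the associated graded ring. Let $\scrU=\scrU^\omega\ltimes(1+\m)$, where units act on equations by multiplication.
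\end{enumerate}
\end{notation}

The equation $F_\gamma$ has weight at least $hr$ if and only if $\val\gamma\geq r$. Modulo any $\scrO_{>c}$, the groups $\scrU^\omega$ and $\scrU$ act through unipotent algebraic groups. In particular we may use Moser's method: if $F_s$ is a polynomial family and
\[
\partial_sF_s=D_s*F_s+k_sF_s
\]
with $D_s$ and $k_s$ polynomial families of positive weight, then $F_s\in\scrU*F_0$. If $k_s=0$, then $F_s\in\scrU^\omega*F_0$.

\begin{prop}\label{prop:torelli}
Suppose that $F\in\scrO$ and that $F|_{t=0}$ defines a Du Val singularity of type $\Delta$.
\begin{enumerate}
\item There are an automorphism $\varphi$ fixing $t$ and an arc $\gamma$ with $\varphi*F=F_\gamma$.
\item Suppose that $F$ has weight at least $hr$, and fix a graded automorphism carrying the degree $h$ part of $F|_{t=0}$ to $f$. Then $\varphi$ can be chosen filtered, with $\varphi$ and $u(\gamma)$ polynomial in the coefficients of $F$. If $F\equiv F_{\gamma_0}$ modulo $\scrO_{>hr}$, then $\varphi$ can be chosen in $\scrU^\omega$, and equal to $1$ when $F=F_{\gamma_0}$.
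\item The arcs $\gamma$ which occur in \textnormal{(1)} form a single orbit of $\Aut\Phi$, and the action of $\Aut\Phi$ is realised by filtered automorphisms.
\end{enumerate}
\end{prop}
\begin{proof}
(1) and (2). After a change of $x,y,z$ and a rescaling, $F|_{t=0}$ is $f$ plus terms of degree greater than $h$. In (2) this change is graded. Since $\deg\phi_i<h$, any homogeneous $G$ of degree greater than $h$ equals $\delta_0(G)*f$. So applying $\exp(-\delta_0(G))$ to the lowest such term repeatedly, we reach $F|_{t=0}=f$.

Next, for $j=1,2,\dots$ in turn, let $G_j$ be the coefficient of $t^j$ in the current equation, and apply $\exp(-t^j\delta_0(G_j))$. This leaves the earlier coefficients unchanged and moves $G_j$ into the span of the $\phi_i$. The composite converges, which proves (1).

In the setting of (2), each derivation used has weight at least $0$. If $F\equiv F_{\gamma_0}$, each has positive weight, since $\delta_0(\phi_i)=0$. If $F=F_{\gamma_0}$, each is zero. Polynomial dependence is clear from the construction.

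(3) The group $W$ does not change $F_\gamma$. The diagram automorphisms are induced by graded automorphisms of the family $\mathbf F=0$ which preserve the relative $2$-form; they come from the normalizer in $\mathrm{SL}_2$ of the Kleinian group \cite{Sl}. So all of $\Aut\Phi$ is realised.

Conversely, suppose that $\varphi*F_\gamma=F_{\gamma'}$ with $\varphi$ fixing $t$. The reduction $\theta$ of $\varphi$ modulo $t$ satisfies $\theta*f=f$. The induced automorphism of the quotient singularity lifts to $(\C^2,0)$, and so $\theta$ does not lower degrees. Let $\theta_0$ be its graded part.

Apply the procedure above to $\theta_0*\mathbf F$, with the variables $u_i$ in place of $t$. This extends $\theta_0$ to a graded automorphism of the family which preserves the relative $2$-form. It induces isometries between the root lattices of the smooth fibres. Comparing periods, it acts on the base through an element of $\Aut\Phi$. Composing with its inverse, we may assume that $\theta_0=1$.

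Now choose $r$ with $hr<1$. Then $\varphi\in\scrU^\omega$, and $F_\gamma\equiv f$ modulo $\scrO_{>hr}$. Apply (2) to $\exp(s\log\varphi)*F_\gamma$. This gives a polynomial family $\psi_s$ fixing $t$, with $\psi_s*F_\gamma=F_{a_s}$, $a_0=u(\gamma)$ and $a_1=u(\gamma')$. Differentiating, $\partial_sF_{a_s}=D_s*F_{a_s}$ with $D_s$ vertical. Applying $\kappa_{a_s}$ gives $\partial_sa_s=0$, and so $u(\gamma)=u(\gamma')$.
\end{proof}

Let $(\scrR,\omega,t)$ be a triple with $\scrR/t$ Du Val, and write $\scrR=\scrO/F$ with $\omega=\Res(\Omega/F)$. We call the arc in \ref{prop:torelli} the \emph{period arc} of the triple.

Up to $\Aut\Phi$, it depends only on the isomorphism class of the triple. Indeed, an isomorphism lifts to an automorphism of $\scrO$ fixing $t$, after which the two equations are $F$ and $F(1+kF)$ for some $k$. The family $F_s=F(1+skF)$ satisfies $\partial_sF_s=(F_sq_s\partial_x)*F_s$, where $q_s\in x\scrO$ and $\partial_xq_s=-k(1+skF)^{-2}$. Integrating gives an automorphism fixing $t$ which relates the two equations.

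By homogeneity, multiplying $\omega$ by $b\in\C^\times$ multiplies the period arc by $b$. Replacing $t$ by $t/c$ replaces $\gamma(t)$ by $c\gamma(ct)$.

The following is a form of the standard description of cDV equations \cite{R}.

\begin{lemma}\label{lem:elephant}
If $t$ minimizes the Milnor number of the section $\scrR/t$, then the period arc is admissible.
\end{lemma}
\begin{proof}
We may assume that $\scrR=\scrR_\gamma$. We must show that $F_\gamma$ has degree at least $h$ when $t$ is given degree $d$. If not, we show that the section $t=\varepsilon x$ has Milnor number less than $n$, for general small $\varepsilon$.

In Type $A$ we have $F_\gamma=yz+B(x,t)$, and the condition says that $B$ has multiplicity $n+1$. If it has multiplicity $k\leq n$, then the section has type $A_{k-1}$.

In Type $D$ we have $F_\gamma=z^2+xy^2+2v(t)y+Q(x,t)$, and the condition says that $B=xQ-v^2$ has multiplicity $n$. Suppose that it has multiplicity $k<n$. If $\val v=1$, the section has type $A_1$. Otherwise $k\geq3$ since $\scrR$ is singular, and completing the square turns the section into $z^2+xy^2+x^{k-1}\cdot\text{unit}$. This has Milnor number $k$.

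In Type $E$ we have $F_\gamma=z^2+y^3+yP(x,t)+Q(x,t)$. The condition says that the multiplicities of $(P,Q)$ are at least $(3,4)$, $(3,5)$, $(4,5)$ for $n=6,7,8$ respectively. If it fails, the section is not of type $E_n$. It is a small deformation of $E_n$, so its Milnor number is smaller.
\end{proof}

\subsection{Flops}
The ring $\scrR_\gamma$ is isolated if and only if $\gamma$ is regular. For a set $J$ of vertices of $\Delta$, write $\Phi_J$ and $W_J$ for the corresponding root system and Weyl group. Over $\h/W_J$, the family $\mathbf F=0$ has a simultaneous partial resolution which extracts the curves not in $J$.

\begin{theorem}[{\cite{P,KM}}]\label{thm:PKM}
Let $\gamma$ be regular. The flopping contractions $\scrX\to\Spec\scrR_\gamma$ are precisely the pullbacks of these partial resolutions along the arcs $\sigma\gamma$, where $J\neq\Delta$ and $\sigma\in W$ satisfy $\sigma w\sigma^{-1}\in W_J$.

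The $3$-fold $\scrX$ is smooth if and only if, for each component of $J$, the basic invariant of top degree of that component vanishes to order one along $\sigma\gamma$.
\end{theorem}

In the smooth case, the roots of a component with Coxeter number $h'$ have valuation $1/h'$, and the monodromy is a Coxeter element of $W_J$. Moreover, by \cite{BKL} the GV invariant $n_\beta$ is the sum of the valuations of the positive roots outside $\Phi_J$ which restrict to the class $\beta$.

\section{Normalization}\label{sec:norm}

The purpose of this section is to describe the orbits of $\scrU$ in terms of arcs, and to find a unique normal arc in each (see \ref{thm:normal}). Throughout, $\gamma$ is admissible and weights are taken with $r=\val\gamma$, so that every variable has weight at least $1$.

We treat two problems together. In the \emph{volume-preserving case}, read $\scrU^\omega$ and $\scrD^\omega$ for $\scrU$ and $\scrD$, and set $k=0$ everywhere.

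\subsection{Flows}
For $g=\sum_jg_jt^j\in\scrO$, set $\Per_\gamma(g)=\sum_jt^j\Per(g_j)(\gamma)$. For $g\in\scrO_{>1}$ and $k\in\scrO_{>0}$, define
\[
X_{g,k}(\gamma)=\partial_t\Per_\gamma(g)-\Per_\gamma(k).
\]

\begin{lemma}\label{lem:key}
The series $X_{g,k}(\gamma)$ form exactly the space $\scrD(\gamma)$ of \eqref{eq:D}. Furthermore, for any derivation $D$ and any $k\in\scrO$,
\begin{equation}\label{eq:key}
\kappa_{u(\gamma)}(D*F_\gamma+kF_\gamma)=du_\gamma\big(\partial_t\Per_\gamma(Dt)-\Per_\gamma(k)\big).
\end{equation}
\end{lemma}
\begin{proof}
An invariant of degree $j$ has valuation at least $rj$ along $\gamma$. Thus \ref{lem:per} gives $\Per_\gamma(\scrO_{>c})=\scrL^{>c}(\gamma)$, and the first statement follows.

Set $g=Dt$ and $a=u(\gamma)$. The vertical part of $D$ does not contribute to the left hand side of \eqref{eq:key}, and
\[
(g\partial_t)*F_\gamma=g\textstyle\sum_j(\partial_ta_j)\phi_j-(\partial_tg)F_\gamma .
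\]
Now apply \eqref{eq:kappa} with $\lambda=\gamma$ and $v=\partial_t\gamma$.
\end{proof}

Fix the leading term $t^r\gamma_r$, and give the coordinates of $\gamma_\rho$ \emph{level} $\rho-r$. By homogeneity,
\begin{equation}\label{eq:tri}
\text{the $t^\rho$-coefficient of $X_{g,k}(\gamma)$ is a polynomial of level less than $\rho-r$.}
\end{equation}
So for polynomial families $g_s$ and $k_s$, the equation
\begin{equation}\label{eq:flow}
\partial_s\gamma_{(s)}=X_{g_s,k_s}(\gamma_{(s)}),\qquad\gamma_{(0)}=\gamma,
\end{equation}
can be solved level by level. Its unique solution is polynomial in $s$, and we call it a \emph{flow}.

Flows preserve the monodromy, by equivariance. They also preserve the root valuations. Indeed, by \eqref{eq:div} the series $p=\alpha(\gamma_{(s)})$ satisfies a linear equation
\begin{equation}\label{eq:root}
\partial_sp=\partial_t(\beta_sp)-\beta'_sp,\qquad\val\beta_s>1,\quad\val\beta'_s>0 .
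\end{equation}

\begin{prop}\label{prop:flow}
If $\gamma_{(s)}$ is a flow, then $F_{\gamma_{(s)}}\in\scrU*F_\gamma$. Conversely, for every $F\in\scrU*F_\gamma$ there is a flow such that $\gamma_{(1)}$ is a period arc of $F$.
\end{prop}
\begin{proof}
Given a flow, set $a_s=u(\gamma_{(s)})$ and
\[
G_s=\partial_sF_{a_s}-(g_s\partial_t)*F_{a_s}-k_sF_{a_s}\in\scrO_{>hr}.
\]
By \eqref{eq:key}, $\kappa_{a_s}(G_s)=0$. Hence $G_s=\delta_{a_s}(G_s)*F_{a_s}$, and Moser's method applies.

Conversely, join $F_\gamma$ to $F$ by a one-parameter subgroup of $\scrU$, and apply \ref{prop:torelli}(2) to this path. We obtain a polynomial family $\psi_s\in\scrU$ with $\psi_s*F_\gamma=F_{a_s}$, where $a_0=u(\gamma)$ and $a_1$ lifts to a period arc of $F$. Differentiating and applying $\kappa_{a_s}$ gives
\begin{equation}\label{eq:aflow}
\partial_sa_s=\kappa_{a_s}\big((g_s\partial_t)*F_{a_s}+k_sF_{a_s}\big)
\end{equation}
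for some $g_s\in\scrO_{>1}$ and $k_s\in\scrO_{>0}$. Since $\kappa$ is graded, this equation is triangular as in \eqref{eq:tri}, and so its solution is unique. If $\gamma_{(s)}$ solves \eqref{eq:flow} for these $g_s$ and $k_s$, then $u(\gamma_{(s)})$ also solves \eqref{eq:aflow}, by \eqref{eq:key}. Thus $u(\gamma_{(1)})=a_1$.
\end{proof}

\subsection{Normal forms}
Let $\mathbb A_\rho$ be the affine space of series with leading term $t^r\gamma_r$ and exponents in $\frac1{|W|}\Z$, truncated after $t^\rho$. The vector fields on $\mathbb A_\rho$ satisfying \eqref{eq:tri} form a finite-dimensional nilpotent Lie algebra. Hence the $X_{g,k}$ generate a unipotent algebraic group $\mathbb G_\rho$ acting on $\mathbb A_\rho$. Each element changes a coefficient by adding a polynomial in the earlier ones.

\begin{definition}
Two arcs with the same leading term are \emph{flow equivalent} if, for every $\rho$, their truncations lie in the same $\mathbb G_\rho$-orbit.
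\end{definition}

Every flow stays in one class. The next lemma says that commutators of flows give no new directions.

\begin{lemma}\label{lem:tangent}
The tangent space at $\gamma$ to its $\mathbb G_\rho$-orbit is the truncation of $\scrD(\gamma)$.
\end{lemma}
\begin{proof}
One inclusion is \ref{lem:key}. For the other, the Lie algebra of $\mathbb G_\rho$ is spanned by the conjugates of the $X=X_{g,k}$ under finite products $\Psi$ of their exponentials. So it suffices to show that the velocity $\xi$ at $s=0$ of the polynomial path $\gamma_{(s)}=\Psi\exp(sX)\Psi^{-1}\gamma$ lies in $\scrD(\gamma)$, up to terms of arbitrarily high order.

By \ref{prop:flow}, the path $F_{\gamma_{(s)}}$ lies in $\scrU*F_\gamma$. Modulo $\scrO_{>c}$ this is an orbit of an algebraic group. So for every $c$, the velocity of $F_{\gamma_{(s)}}$ is congruent modulo $\scrO_{>c}$ to $D*F_\gamma+kF_\gamma$, for some $D$ and $k$ of positive weight. Applying $\kappa_{u(\gamma)}$ and \eqref{eq:key}, we see that $du_\gamma(\xi)$ lies in $du_\gamma(\scrD(\gamma))$ up to arbitrarily high order.

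Both $\xi$ and $\scrD(\gamma)$ are $Z(\gamma)$-valued. By \ref{lem:cramer}, $du_\gamma$ has a left inverse on such series, and this lowers valuations by a bounded amount. The claim follows.
\end{proof}

The following is the main result of this section.

\begin{theorem}\label{thm:normal}
Let $\gamma$ be admissible.
\begin{enumerate}
\item The spaces $L_\rho=L_\rho(\gamma)$ depend only on the flow equivalence class of $\gamma$.
\item Choose a complement $C_\rho$ to $L_\rho$ in $\h$ for each $\rho>r$. Then the class contains exactly one arc $\gamma'$ with $\gamma'_\rho\in C_\rho$ for all $\rho>r$. It has no terms with $\rho>\max(M,r)$, where $M$ is as in \textnormal{\ref{lem:cramer}}.
\item If $\gamma'$ is flow equivalent to $\gamma$, then $F_{\gamma'}\in\scrU*F_\gamma$, and $\gamma'$ has the same monodromy and root valuations as $\gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $H\subseteq\mathbb G_\rho$ be the stabilizer of the coefficients of $\gamma$ below $t^\rho$. It acts on $\gamma_\rho$ by translations, through a homomorphism $H\to\h$. Since $H$ is unipotent, it is connected, and so the image is that of its Lie algebra. By \ref{lem:tangent}, this image is $L_\rho(\gamma)$. Moving $\gamma$ within its orbit conjugates $H$ by an element which itself acts on the last coefficient by a translation. The image is therefore unchanged.

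(2) By the proof of (1), if two equivalent arcs agree below $t^\rho$, then their $t^\rho$-coefficients differ by an element of $L_\rho$. Uniqueness follows.

For existence we proceed by induction on $\rho$. Choose $X_{g,k}$ whose value at the current arc has valuation at least $\rho$, and has $t^\rho$-coefficient equal to minus the $L_\rho$-component of the current coefficient. By \eqref{eq:tri}, its flow at time one fixes the earlier coefficients and moves this one into $C_\rho$. In the limit we obtain $\gamma'$.

Suppose that $\rho>M$, and that $v\in Z(\gamma)$ satisfies $wv=e^{2\pi i\rho}v$. By \ref{lem:cramer}, $t^{\rho+1}v=\Per_\gamma(g)$ for some $g$ of weight at least $\rho+1-M>1$. Hence $v\in L_\rho$. In particular $\gamma'_\rho\in L_\rho\cap C_\rho=0$ when also $\rho>r$.

(3) The bound $M$ is the same for all the arcs in the induction. So at each stage with $\rho>M$ we may take $k=0$ and $g$ of weight at least $\rho+1-M$. The corresponding elements of $\scrU$ from the proof of \ref{prop:flow} then tend to the identity, and their product converges. Thus each arc lies in the same $\scrU$-orbit as the arc in (2), and has the same monodromy and root valuations. Now use uniqueness.
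\end{proof}

\begin{notation}
Write $\NF(\gamma)$ for the arc in \ref{thm:normal}(2) with $C_\rho=L_\rho^\perp$. It is the unique normal arc in the class of $\gamma$. Since $\scrD(\gamma)$ transforms in the same way as $\gamma$, the operation $\NF$ commutes with $\gamma(t)\mapsto b\,\sigma\gamma(ct)$ for $b,c\in\C^\times$ and $\sigma\in\Aut\Phi$.
\end{notation}

\section{Classification}

In this section we pass from the group $\scrU$ to arbitrary isomorphisms, and prove \ref{thm:A}. It remains to understand the part of weight one of the function $t$.

\begin{definition}
Let $\gamma$ be admissible, and let $F^0$ be the part of $F_\gamma$ of weight $hr$. A \emph{frame} is a nonzero linear form $\ell$ in the variables of weight one, such that $F^0|_{\ell=0}$ is carried to $f$ by a graded isomorphism. Write $\gamma^\ell$ for a period arc of $(\scrR_\gamma,\omega_\gamma,\ell)$.
\end{definition}

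The Jacobian ideal of $f$ contains every polynomial of degree $h$. So the orbit of $f$ under graded automorphisms is open, and the frames form a Zariski open set containing $t$. If $r>1/d$, then the frames are just the nonzero multiples of $t$. In all cases, $\gamma^\ell$ is computed by the procedure in \ref{prop:torelli}.

\begin{lemma}\label{lem:frame}
Let $\ell$ be a frame.
\begin{enumerate}
\item There is a filtered isomorphism $(\scrR_\gamma,\omega_\gamma,\ell)\cong(\scrR_{\gamma^\ell},\omega_{\gamma^\ell},t)$. Up to $\Aut\Phi$, the arcs $\gamma$ and $\gamma^\ell$ have the same monodromy and root valuations.
\item Let $\tau\in\ell+\scrO_{>1}$ and $v\in1+\m$. Up to $\Aut\Phi$, the period arc of $(\scrR_\gamma,v\omega_\gamma,\tau)$ is flow equivalent to $\gamma^\ell$. If $v=1$, this holds in the volume-preserving sense.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After a graded linear change of coordinates we may regard $\ell$ as $t$. The isomorphism is then given by \ref{prop:torelli}(2).

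The set of frames is connected, so it suffices to prove that the monodromy and root valuations are constant in a small holomorphic family $\ell_s$. As the orbit of $f$ is open, the graded automorphism in \ref{prop:torelli}(2) can be chosen holomorphically in $s$. We obtain a holomorphic family of filtered automorphisms $\psi_s$ with $\psi_s*F_\gamma=F_{a_s}$. Differentiating gives \eqref{eq:aflow} with $k_s=0$, where now $g_s$ has weight at least $1$.

Solve \eqref{eq:flow} for this $g_s$, starting from a lift of $a_0$. The coefficient of $t^r$ satisfies a polynomial differential equation. Each later coefficient satisfies an inhomogeneous linear equation, once the earlier ones are known. So the solution exists on a disc, and it lifts $a_s$ by \eqref{eq:key} and uniqueness of solutions. Its monodromy is constant by equivariance. Each root satisfies \eqref{eq:root} with $\beta'_s=0$ and $\val\beta_s\geq1$. This is a triangular homogeneous linear system in the coefficients of $p$, and so $\val p$ is constant.

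(2) By (1) we may assume that $\ell=t$. The substitution $t\mapsto\tau$ lies in $\scrU^\omega$, and multiplication by $v^{-1}$ lies in $\scrU$. Now apply \ref{prop:flow}.
\end{proof}

\begin{theorem}\label{thm:class}
Every cDV singularity is isomorphic to $\scrR_\gamma$ for a normal arc $\gamma$, which is a polynomial in a root of $t$. For normal arcs $\gamma$ and $\gamma'$, we have $\scrR_\gamma\cong\scrR_{\gamma'}$ if and only if they have the same diagram and
\begin{equation}\label{eq:class}
\gamma'=b\,\sigma\NF(\gamma^\ell)
\end{equation}
for some $b\in\C^\times$, some $\sigma\in\Aut\Phi$ and some frame $\ell$. In that case the monodromy and root valuations agree up to $\Aut\Phi$. If $r>1/d$, then \eqref{eq:class} says that $\gamma'(t)=b\,\sigma\gamma(ct)$ for some $b$, $c$ and $\sigma$.

The same statements hold for pairs $(\scrR,\omega)$, using volume-preserving normal arcs. Then $b=1$ in \eqref{eq:class}, and $b=c$ in the last formula.
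\end{theorem}
\begin{proof}
Existence follows from \ref{prop:torelli}, \ref{lem:elephant} and \ref{thm:normal}. If \eqref{eq:class} holds, then the singularities are isomorphic by \ref{lem:frame}(1), \ref{thm:normal}(3) and \ref{prop:torelli}(3).

Conversely, let $\iota\colon\scrR_{\gamma'}\to\scrR_\gamma$ be an isomorphism. It carries $\omega_{\gamma'}$ to $bv\omega_\gamma$ for some $b\in\C^\times$ and $v\in1+\m$. In the volume-preserving case $b=v=1$.

The part of weight one of an element of the maximal ideal depends only on its class in the cotangent space. The condition that it be a frame is Zariski open and nonempty. So there exists $\tau\in\scrR_\gamma$ such that the parts of weight one of $\tau$ and $\iota^{-1}\tau$ are frames $\ell_1$ for $\gamma$ and $\ell_2$ for $\gamma'$ respectively. The section $\tau=0$ shows that the two diagrams agree.

Apply \ref{lem:frame}(2) on both sides to the triple $(\scrR_\gamma,bv\omega_\gamma,\tau)$. Up to $\Aut\Phi$, it shows that $b\gamma^{\ell_1}$ is flow equivalent to $(\gamma')^{\ell_2}$. By \ref{lem:frame}(1) and \ref{thm:normal}(3), the monodromy and root valuations of $\gamma$ and $\gamma'$ agree. In particular they have the same $r$.

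Each step in the resulting chain from $\gamma'$ to $\gamma$ is realised by a filtered automorphism of $\scrO$. We may therefore replace $\iota$ by a filtered isomorphism, which still preserves volume forms if $\iota$ did. The part $\ell$ of weight one of $\iota(t)$ is then a frame. Applying \ref{lem:frame}(2) with $\tau=\iota(t)$ shows that $\gamma'$ is flow equivalent to $b\,\sigma\gamma^\ell$ for some $b$ and $\sigma$. Since $\gamma'$ is normal, \ref{thm:normal}(2) gives \eqref{eq:class}.

Finally, if $r>1/d$ then $\ell=t/c$, and $\gamma^\ell(t)=c\gamma(ct)$ is already normal.
\end{proof}

\begin{cor}\label{cor:flops}
Consider regular normal arcs modulo the relation \eqref{eq:class}.
\begin{enumerate}
\item Those whose monodromy fixes a nonzero vector correspond bijectively to the isomorphism classes of bases of Gorenstein terminal $3$-fold flops.
\item Those which satisfy the smoothness condition of \textnormal{\ref{thm:PKM}}, for some $J$ and $\sigma$, correspond bijectively to the derived equivalence classes of contraction algebras of smooth flops.
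\end{enumerate}
\end{cor}
\begin{proof}
An element of $W$ is conjugate into a proper $W_J$ if and only if it fixes a nonzero vector. So (1) follows from \ref{thm:PKM} and \ref{thm:class}. For (2), two smooth flops have derived equivalent contraction algebras if and only if their bases are isomorphic \cite{JKM}.
\end{proof}

The following illustrates the computation. It is the Type $D$ counterpart of the family $\mathsf x^2+\mathsf{xy}+\lambda\mathsf y^2$ in \cite{Z}.

\begin{example}
Take $\Delta=D_4$, $w=1$ and $r(\alpha)=1$ for all $\alpha$. These are the four-curve flops of Type $D_4$ whose GV invariants are all equal to one. The exponents are $1,3,3,5$.

The space $L_2$ is the hyperplane spanned by $\nabla u_i(\gamma_1)$ for $i\leq3$, and $L_\rho=\h$ for $\rho\geq4$. The space $L_3$ is spanned by $L_2$ together with the $t^3$-coefficient of
\[
t\gamma-\tfrac13\partial_t(t^2\gamma)=-\tfrac13\gamma_2t^3+\cdots .
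\]
Let $v$ span $L_2^\perp$. After scaling, the normal arcs are
\[
t\gamma_1,\qquad t\gamma_1+t^2v,\qquad t\gamma_1+t^3v .
\]
By \ref{thm:class}, there are exactly three singularities for each $\Aut\Phi$-orbit of lines $\C\gamma_1$ lying on no root hyperplane.
\end{example}

\section{Special cases}

This section makes the classification explicit in three settings. We count moduli in \S\ref{sec:moduli}, consider double ADE quivers in \S\ref{sec:quiver}, and prove \ref{thm:C} in \S\ref{sec:simple}.

\subsection{The number of moduli}\label{sec:moduli}
Let $\gamma$ be regular and admissible.

\begin{notation}\label{not:T}
For $\rho>0$, set
\[
T_\rho=\{v\in\h\mid wv=e^{2\pi i\rho}v,\text{ and }\alpha(v)=0\text{ whenever }r(\alpha)>\rho\},
\]
and set $T=\prod_\rho t^\rho T_\rho$. Since $T_\rho\subseteq T_{\rho+1}$, this is a $\C[[t]]$-module. It has a basis $t^{\rho_i}v_i$, where $v_1,\dots,v_n$ is a basis of $\h$ and each $\rho$ occurs $\dim T_\rho/T_{\rho-1}$ times among the $\rho_i$.
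\end{notation}

The arcs with the same monodromy and root valuations as $\gamma$ form a dense open subset of $T$. By \ref{thm:class}, the isomorphism class of $(\scrR_\gamma,\omega_\gamma)$ in this set is swept out by volume-preserving flows and changes of frame, up to a finite group. By \ref{lem:tangent}, flows contribute the directions $\partial_t\scrL^{>1}(\gamma)$. By the proof of \ref{lem:frame}, frames contribute $\partial_t\Per_\gamma(g)$ for $g$ of weight one. Together these span $\partial_t\scrL^{>0}(\gamma)$. We call the codimension of this space in $T$ the \emph{number of moduli}.

\begin{theorem}\label{thm:moduli}
The number of moduli of $(\scrR_\gamma,\omega_\gamma)$ is
\[
\sum_{\alpha>0}r(\alpha)-\sum_{i=1}^n\rho_i-n+1 .
\]
For the base of a smooth flop it equals $\sum_\beta n_\beta-\sum_i\lfloor\rho_i\rfloor-n+1$.
\end{theorem}
\begin{proof}
Let $\scrL$ be the free $\C[[t]]$-module generated by the $\nabla u_i(\gamma)$. By \eqref{eq:div} and admissibility, $\scrL\subseteq T$ and $\scrL^{>0}\subseteq tT$. Comparing determinants gives
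\[
\dim T/\scrL=\textstyle\sum_{\alpha>0}r(\alpha)-\sum_i\rho_i .
\]
Moreover $\dim\scrL/\scrL^{>0}=1$ and $\dim T/tT=n$. Since $\partial_t\colon tT\to T$ is bijective,
\[
\dim T/\partial_t\scrL^{>0}=\dim tT/\scrL^{>0}=\dim T/\scrL+1-n .
\]
This proves the first formula.

For a smooth flop, the positive roots outside $\Phi_J$ contribute $\sum n_\beta$. A component of $J$ of rank $n'$ has $n'h'/2$ positive roots, each of valuation $1/h'$. So the positive roots of $\Phi_J$ contribute $|J|/2$. The fractional parts of the $\rho_i$ also sum to $|J|/2$, since $w$ is a real transformation with exactly $|J|$ eigenvalues different from $1$.
\end{proof}

\begin{example}
If $w=1$, then $\sum\rho_i$ is the largest value of $\sum r(\alpha)$ over linearly independent sets of $n$ roots. When all $r(\alpha)=1$, the number of moduli is $|\Phi^+|-2n+1$. This equals $5$, $25$, $50$, $105$ for $D_4$, $E_6$, $E_7$, $E_8$ respectively.
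\end{example}

\subsection{Double ADE quivers}\label{sec:quiver}
Let $\gamma$ be regular with $w=1$, and let $\alpha_1,\dots,\alpha_n$ be the simple roots. On the double of $\Delta$, with a loop $l_i$ at each vertex $i$, consider the potential
\[
\Big(\sum_il_i\Big)\sum_a(aa^*-a^*a)-\sum_iP_i(l_i),\qquad\text{where } P_i'(t)=\alpha_i(\gamma(t)).
\]
Its Jacobi algebra is the contraction algebra of a crepant resolution of $\scrR_\gamma$ \cite{QB,K}. Thus, taking the simple roots as coordinates, the following normalizes these potentials within their derived equivalence classes.

\begin{theorem}\label{thm:split}
Let $p_1,\dots,p_n$ be linear coordinates on $\h$. Let $t^{\nu_1},\dots,t^{\nu_n}$, with $\nu_1\leq\dots\leq\nu_n$, be the invariant factors of the Jacobian matrix of $u$ along $\gamma$.
\begin{enumerate}
\item Suppose that $r>1/d$. After renumbering the coordinates, the volume-preserving flow class of $\gamma$ contains exactly one arc $\gamma'$ such that
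\[
p_1(\gamma')=ct^r\text{ for some }c\in\C^\times,\qquad\deg p_k(\gamma')\leq\nu_k-2\quad(2\leq k\leq n).
\]
\item In Type $A$, write $\gamma=(q_0,\dots,q_n)$ with $\sum q_j=0$, and take $p_k=q_k-q_0$. Then
\[
\nu_k=\textstyle\sum_{j<k}\val(q_k-q_j),
\]
where the $q_k$ are numbered successively so as to minimize the right hand side. In the remaining case $r=1$, statement \textnormal{(1)} holds in these coordinates with the bound for $k=2$ raised to $\nu_2-1$.
\item In Type $D$, write $\gamma=(p_1,\dots,p_n)$ in the standard coordinates, with $v_j=\val p_j<\infty$. Then
\[
\nu_k=\sum_{j<k}\val(p_k^2-p_j^2)-v_k+\min(2v_k,c_k),\qquad c_k=\max\Big(0,\sum_{j\geq k}v_j-\sum_{j<k}v_j\Big),
\]
where again the numbering is chosen successively to minimize the right hand side.
\end{enumerate}
\end{theorem}

If some $p_j$ vanishes in (3), replace it by a high power of $t$. This does not affect the $\nu_k$.

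\begin{proof}
(1) Apply Gaussian elimination over $\C[[t]]$ to the basis $\nabla u_i(\gamma)$ of $\scrL$, always choosing a pivot of least valuation. After renumbering the coordinates, this gives a basis $b_1=\gamma,b_2,\dots,b_n$ with
\begin{equation}\label{eq:basis}
p_j(b_k)=0\quad(j<k),\qquad\val b_k=\val p_k(b_k)=\nu_k .
\end{equation}
The first step replaces $\nabla u_i(\gamma)$ by $\nabla u_i(\gamma)-c_i\gamma$, where $\val c_i\geq r(m_i-1)\geq rd>1$ for $i\geq2$. Hence $b_k\in\scrL^{>1}$ for $k\geq2$. Since $\scrL^{>1}$ has colength two in $\scrL$, it has basis $t^2b_1,b_2,\dots,b_n$.

Thus, for integers $\rho>r$, the space $L_\rho$ defined by $\scrD^\omega$ is spanned by the leading coefficients of those $b_k$ with $\nu_k\leq\rho+1$. By \eqref{eq:basis}, the vanishing of the corresponding $p_k$ defines a complement $C_\rho$. Now apply \ref{thm:normal}(2).

(2) The module $\scrL$ consists of the vectors $(Q(q_k)-Q(q_0))_k$ with $Q\in\C[[t]][x]$. The Newton polynomials $Q=\prod_{j<k}(x-q_j)$ give a basis satisfying \eqref{eq:basis}, with $b_k$ of weight at least $(k-1)r$. If $r=1$ and $n\geq2$, then $\scrL^{>1}$ has colength three, and so it has basis $t^2b_1,tb_2,b_3,\dots,b_n$. The rest is as in (1).

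(3) The basic invariants are the even power sums and $\pi=\prod p_j$. So $\scrL$ consists of the vectors $(Q(p_i^2)/p_i)_i$, where $Q\in\C[[t]][x]$ and $\pi$ divides $Q(0)$. Such a vector vanishes in the first $k-1$ coordinates if and only if $Q=Q_1\prod_{j<k}(x-p_j^2)$, where $\val Q_1(0)\geq c_k$. The least possible valuation of its $i$-th coordinate, for $i\geq k$, is therefore
\[
\textstyle\sum_{j<k}\val(p_i^2-p_j^2)-v_i+\min(2v_i,c_k).
\]
Choosing $i$ to minimize this at each step gives \eqref{eq:basis}.
\end{proof}

\subsection{Flops without moduli}\label{sec:simple}
Let $\scrX\to\Spec\scrR$ be a smooth flop. By \ref{thm:class} and \ref{thm:PKM}, it is pulled back along a convergent admissible arc in some $\h/W_J$. Its deformations are obtained by perturbing this arc on a small disc \cite{P,BKL}. It is \emph{$0$-modal} if only finitely many isomorphism classes of flops occur in all sufficiently small perturbations.

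\begin{theorem}\label{thm:simple}
The $0$-modal smooth flops are precisely those listed in \textnormal{\ref{thm:C}}.
\end{theorem}
\begin{proof}
The bases in (1) and (2) of \ref{thm:C} are the simple hypersurface singularities $A_{2k-1}$ and $D_{2k+2}$. So these flops are $0$-modal.

We next give two tests for moduli. Suppose that a perturbed arc passes through the image of $\lambda\in\h$, and that the system $\Phi_\lambda$ of roots vanishing at $\lambda$ is irreducible and disjoint from $\Phi_J$. Then $\h\to\h/W_J$ is \'etale at $\lambda$, so the arc lifts to $\h$ near this point, and the Taylor coefficients of the lift can be perturbed freely. By openness of versality, the perturbed $3$-fold contains a flop of type $\Phi_\lambda$. The leading term of its arc is proportional to that of the projection of the lift to the span of $\Phi_\lambda$. Hence the flop is not $0$-modal if either of the following occurs in arbitrarily small perturbations.
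\begin{enumerate}
\item[(a)] $\Phi_\lambda=A_3$. Varying the linear coefficient varies the cross-ratio of the four branches of the resulting $cA_3$ singularity.
\item[(b)] $\Phi_\lambda=A_2$, and the projection vanishes to order at least two. Varying the quadratic coefficient gives infinitely many singularities, by \ref{thm:class} with $r=2$.
\end{enumerate}

Define the \emph{height} of a root to be the sum of its coefficients at the vertices outside $J$. Let $N$ be the height of the highest root, which is the sum of the lengths of the flopping curves. We split the proof into cases.

(1) $N\geq3$.

The root spaces of positive height are generated by those of height one. So there are roots $\alpha_1,\alpha_2,\alpha_3$ of height one such that $\alpha_1+\alpha_2$ and $\alpha_1+\alpha_2+\alpha_3$ are roots. Then $(\alpha_1,\alpha_2)=-1$ and $(\alpha_1+\alpha_2,\alpha_3)=-1$. No two of the $\alpha_i$ are opposite, so after renumbering $(\alpha_1,\alpha_3)=0$ and $(\alpha_2,\alpha_3)=-1$.

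These roots span a system $A_3$ which is disjoint from $\Phi_J$. Take a small general $\lambda$ orthogonal to it, and add a constant to the arc so that it passes through the image of $\lambda$. Then (a) applies.

(2) $N\leq2$, and there are two curves.

Both curves have length one. By admissibility and \ref{thm:PKM}, each component of $J$ has Coxeter number at most $d$. This excludes Type $D$, where $J$ would contain two adjacent vertices, and Type $E_6$, where $J$ would be $D_4$. In Types $E_7$ and $E_8$ there are not two vertices of length one. In Type $A$ it forces $J=\emptyset$, and so $\Delta=A_2$.

If $r\geq2$, then (b) applies. If $r=1$, then the base is given by three smooth branches, one of them transverse to the other two. This is \ref{thm:C}(2).

(3) $N\leq2$, and there is one curve.

By \cite{KM}, either $\Delta=A_1$, which gives \ref{thm:C}(1), or $\Delta=D_4$ and $J$ consists of the three outer vertices. In the latter case choose coordinates in which the roots are $\pm2q$, $\pm2p_i$ and $\pm q\pm p_1\pm p_2\pm p_3$, with $\Phi_J=\{\pm2p_i\}$. The arc in $\h/W_J$ is given by $q(t)$ and $p_i^2=c_i(t)=e_it+\cdots$, where each $e_i\neq0$. Furthermore $n_2=\val q$.

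Suppose that $n_2\geq2$. The line $s_1+s_2+s_3=0$ meets the conic
\[
e_1s_2s_3+e_2s_1s_3+e_3s_1s_2=0
\]
in $\mathbb P^2$, and all $s_i$ are nonzero at a point of intersection. Scale such a point to be small, and replace $c_i$ by $c_i+s_i^2$. Then $p_i=s_i+e_it/2s_i+\cdots$, so both $q$ and $p_1+p_2+p_3$ vanish to order at least two. The roots vanishing at $t=0$ are $\pm2q$ and $\pm q\pm(p_1+p_2+p_3)$. Hence (b) applies.

Suppose finally that $n_2=1$. By \cite{BW1}, there are exactly three such flops, namely those in \ref{thm:C}(3). Consider a flop in a small perturbation, with invariant $N'$. Each of its curves is a positive multiple of the original class. By deformation invariance \cite{BKL}, its GV invariants are bounded by those of the original flop in the corresponding classes.

The class of its highest root has nonzero GV invariant. Hence $N'\leq2$, and if $N'=2$ then that invariant equals one. By the cases above, this flop is in the list of \ref{thm:C}, and it has bounded GV invariants. There are only finitely many such flops, so the three flops are $0$-modal.
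\end{proof}

\end{document}
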